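\documentclass{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{N}

\title{The unavoidable configurations in point-line\\ incidence graphs are exactly the rational ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
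Solymosi conjectured that $n$ points and $n$ lines in the plane that avoid a fixed configuration have $o(n^{4/3})$ incidences. Balko and Frankl, and independently Solymosi, disproved this using configurations that cannot be realized with rational coordinates. We show that there are no other counterexamples: the conjecture holds for a configuration if and only if it has a rational realization. In fact, every large arrangement within a constant factor of the Szemer\'edi--Trotter bound contains a projective image of any given configuration with rational coordinates. This holds for $m$ points and $n$ lines throughout the range where the term $(mn)^{2/3}$ dominates. It follows that the smallest counterexample has exactly nine points.
\end{abstract}

\section{Introduction}

A \emph{configuration} $(P,\cL)$ consists of a finite set of points and a finite set of lines in the real plane. Its set of \emph{incidences} is $I(P,\cL)=\{(p,\ell)\in P\times\cL: p\in\ell\}$. Two configurations are \emph{isomorphic} if some bijections between their points and between their lines preserve both incidence and non-incidence. A configuration is \emph{rational} if it is isomorphic to one whose points and lines have rational coordinates.

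By the \emph{Szemer\'edi--Trotter theorem}~\cite{ST}, $m$ points and $n$ lines satisfy
\begin{equation}\label{ST}
|I(P,\cL)|= O\big((mn)^{2/3}+m+n\big),
\end{equation}
and integer grids attain this bound. Solymosi proposed that arrangements attaining it contain every possible pattern.

\begin{conjecture}[{\cite[p.~291]{BMP}}]\label{conj}
For each configuration $(P_0,\cL_0)$, any $n$ points and $n$ lines without a subconfiguration isomorphic to $(P_0,\cL_0)$ have $o(n^{4/3})$ incidences.
\end{conjecture}

Solymosi~\cite{Sol06} settled the case of points in general position together with their connecting lines, and Suk and Zhou~\cite{SZ} extended his theorem to curves. Mirzaei and Suk~\cite{MS} obtained a power saving when two families of lines and their crossings are forbidden. Suk and Tomon~\cite{SukTomon} asked about \emph{$k$-fans}, in which $k$ points on a line are all joined to one further point. In general the conjecture is false.

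\begin{theorem}[Balko and Frankl~\cite{BF}]\label{thm-BF}
For every $d$ there is a $k$ such that the extended regular $k$-gon cannot be realized by points whose coordinates are algebraic of degree at most $d$. For $d=1$ this happens exactly when $k\notin\{3,4,6\}$, so Conjecture~\ref{conj} fails for these $k$.
\end{theorem}

Here the \emph{extended regular $k$-gon} consists of the vertices of a regular $k$-gon, their connecting lines, the $k$ points at infinity of these lines, and the line at infinity. Solymosi~\cite{SolPerles} independently observed that every non-rational configuration is a counterexample, for instance the nine-point configuration of Perles. Both papers leave open which configurations satisfy Conjecture~\ref{conj}, and Balko and Frankl also ask for the smallest counterexample.

\section{Our results}

We prove that non-rationality is the only obstruction.

\begin{theorem}\label{thm-main}
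Let $(P_0,\cL_0)$ have rational coordinates and let $\varepsilon>0$. There is a constant $C$ such that every configuration $(P,\cL)$ of $m$ points and $n$ lines with
\[|I(P,\cL)|>\varepsilon(mn)^{2/3}+C(m+n)\]
contains the image of $(P_0,\cL_0)$ under a projective transformation.
\end{theorem}

For example, $(P,\cL)$ contains a projective copy of a square integer grid of any prescribed size, together with all its connecting lines. The theorem completes the list of counterexamples in Theorem~\ref{thm-BF} to a characterization.

\begin{corollary}\label{cor-char}
Conjecture~\ref{conj} holds for $(P_0,\cL_0)$ if and only if $(P_0,\cL_0)$ is rational. In particular, it holds for all configurations with at most eight points or at most eight lines, so the Perles configuration is a smallest counterexample.
\end{corollary}

The positive cases include fans and the extended regular $3$-, $4$- and $6$-gons. A more explicit criterion is not to be expected, since recognizing rational configurations is equivalent to Hilbert's tenth problem over $\Q$~\cite{Stu}.

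The proof has two parts. The first shows that arrangements whose points lie in an arithmetic box contain dense pieces of orbits of the Heisenberg group, to which Leibman's nilpotent Szemer\'edi theorem applies. The second produces the box. For a number field $F$, let $D$ be its degree and $\cO$ its ring of integers, and let $\|\alpha\|$ be the largest absolute value of a conjugate of $\alpha$.

\begin{theorem}\label{thm-box}
Consider a sequence of configurations with $O(k^3)$ points and lines and $\Omega(k^4)$ incidences, where $k\to\infty$. Along a subsequence there is a fixed number field $F\subset\R$ with the following property. After a projective transformation, $\Omega(k^4)$ of the incidences are at points $[\alpha_1:\alpha_2:\alpha_3]$ with $\alpha_i\in\cO$ and $\|\alpha_i\|\le R_i$, where $R_1\ge R_2\ge R_3\ge1$ and $(R_1R_2R_3)^D=O(k^3)$.
\end{theorem}

We claim no priority for Theorem~\ref{thm-box}. Solymosi and Tidor~\cite{SolTid} introduced these boxes and conjectured that they account for all tight examples. They report an AI-generated proof of their conjecture, whose write-up they describe as unverified. We have not used that write-up, and we prove Theorem~\ref{thm-box} in Section~\ref{sec-box} so that our results are unconditional.

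\paragraph{Open problems}
Our proof gives no rate of decay. It does not decide whether the bound $O(n^{4/3-\varepsilon})$ proposed by Mirzaei and Suk~\cite{MS} holds for every rational configuration. It also uses the order of the real line, so it does not cover the complex plane.

\section{Proof of Theorem~\ref{thm-main}}

We work in the projective plane, viewing points and lines as subspaces of $\R^3$, and we use duality freely. A \emph{graph} is a finite set of incidences, called \emph{edges}. Its \emph{vertices} are the points and lines that occur. The edges at a vertex have a natural cyclic order.

We consider sequences of graphs and pass to subsequences without comment. The constants in $\lesssim$, $\gtrsim$ and $\asymp$ are uniform along the sequence. Graphs are \emph{tight of order} $k\to\infty$ if they have $\lesssim k^3$ vertices and $\gtrsim k^4$ edges. By~\eqref{ST}, any $\beta k^3$ vertices of a tight graph meet $\lesssim\beta^{2/3}k^4+k^3$ edges. Hence a tight graph has a tight subgraph with all degrees $\asymp k$. In any graph with $N$ vertices, a set of collinear points meets at most $N$ edges. If the minimum degree is $d$, then at most $N/d$ points are collinear.

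We first cut a graph into smaller ones, in the spirit of~\cite{Sol06}.

\begin{lemma}\label{lem-cells}
Let $X$ have at most $Kr^2s$ points and $Krs^2$ lines, and let $1\le t\le\min(r,s)$. All but $O_K(r^2s^2/t)$ edges can be partitioned into $O(r^2s^2/t^4)$ \emph{cells}, each with $O_K(t^3)$ vertices, so that the edges of a cell at any vertex are consecutive in $X$.
\end{lemma}
\begin{proof}
The cutting lemma~\cite[Chapter~4]{Mat} divides an affine chart into $O(r^2/t^2)$ convex sets. Each is a single point or meets $O(Kts^2)$ lines. We discard the single points, losing $O_K(r^2s^2/t)$ edges by~\eqref{ST}. We subdivide the other sets into $O(r^2/t^2)$ convex sets with $O(Kt^2s)$ points each. For the edges at the points of one set, we repeat this in the dual plane with $s/t$ in place of $r/t$. This gives $O(s^2/t^2)$ cells and loses $O_K(s^2+t^2s)=O_K(ts^2)$ edges per set.
\end{proof}

Next we recall some geometry of numbers over a fixed number field $F$; see~\cite{BV} and~\cite[Chapter~3]{TV}. A \emph{body} $\cB=(\Gamma,B)$ in an $n$-dimensional $F$-space consists of a finitely generated $\cO$-module $\Gamma$ spanning the space, and a product $B$ of unit balls of norms, one for each archimedean place. Its \emph{elements} are the vectors of $\Gamma\cap B$, and $|\cB|$ is their number. We put $\vol\cB=\vol(B)/\mathrm{covol}(\Gamma)$ and $\lambda\cB=(\Gamma,\lambda B)$ for real $\lambda>0$. A body \emph{represents} a projective point if it has a nonzero element on it. Sections, quotients, duals and intersections of bodies are bodies.

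\begin{enumerate}[(B1)]
\item We have $|\cB|\ge e^{-O(n)}\vol\cB$. If the elements of $\cB$ span the space, then $|\cB|\le(2n)^{O(n)}\vol\cB$. These are the theorems of Minkowski and Blichfeldt.
\item For $n\le3$ there are a basis $e_1,\dots,e_n$ and \emph{widths} $R_1\ge\dots\ge R_n$ such that $\Gamma$ and $\bigoplus\cO e_i$ agree up to bounded index, and $B$ agrees with the box $\{\sum\alpha_ie_i:\|\alpha_i\|\le R_i\}$ up to bounded dilation. This follows from Minkowski's second theorem. The case $n=1$ shows that a represented point has a representative $x$ in a bounded dilate of $\cB$ that is \emph{nearly primitive}, meaning that $\cO x$ has bounded index in $Fx\cap\Gamma$.
\item For a subspace $W$, we have $\vol(\cB/W)\vol(\cB\cap W)\le2^{Dn}\vol\cB$ \cite{RS}.
\item For $n=3$ and $V=\vol\cB$, all lines $\ell$ with $\vol(\cB\cap\ell)\ge t$ are represented in a dilate of the dual body that has volume $O(V^2/t^3)$. Indeed, the dual of $\cB/\ell$ is a one-dimensional section of the dual body and has volume $\gtrsim t/V$. So a dilation by $O((V/t)^{1/D})$ suffices.
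\end{enumerate}

The copy of $(P_0,\cL_0)$ comes from the following theorem.

\begin{theorem}[Leibman~\cite{Lei}]\label{thm-leib}
Let $T_1,\dots,T_t$ generate a nilpotent group of measure-preserving transformations of a probability space. Let $g_1(n),\dots,g_l(n)$ be expressions $T_1^{p_1(n)}\cdots T_t^{p_t(n)}$ with integer polynomials $p_j$ vanishing at $0$. If $A$ has positive measure, then so does $\bigcap_i g_i(n)^{-1}A$ for some $n\ge1$.
\end{theorem}

\begin{lemma}\label{lem-heis}
For $(P_0,\cL_0)$ with rational coordinates and $\delta>0$, there is an integer $C$ with the following property. Let $X$ be a graph and $w\in\R^3$. Let $\Omega$ be a finite nonempty set of pairs $(u,v)$ such that $u,v,w$ are independent and $(\langle u\rangle,\langle u,v\rangle)\in X$. If
\[\Omega^+=\{(u+xv+yw,\ v+aw):(u,v)\in\Omega,\ x,y,a\in\Z\cap[-C,C]\}\]
has at most $|\Omega|/\delta$ elements, then the vertices of $X$ include a projective image of $(P_0,\cL_0)$.
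\end{lemma}
\begin{proof}
We enlarge $(P_0,\cL_0)$ so that every point and line is in an incidence. After a rational linear map, each incidence is given by an integer point $(x,y)$ and an integer slope $a$. Let $\Phi$ be the set of these triples.

The maps $S(u,v)=(u+v,v)$, $T(u,v)=(u,v+w)$ and $U(u,v)=(u+w,v)$ define an action of the discrete Heisenberg group, and $T^aU^yS^x(u,v)=(u+xv+yw,v+aw)$. Theorem~\ref{thm-leib} and Furstenberg's correspondence principle give a finite subset $\Sigma$ of this group, depending only on $\Phi$ and $\delta$, with the following property. Every subset of $\Sigma$ of density at least $\delta$ contains $\{T^{na}U^{n^2y}S^{nx}g:(x,y,a)\in\Phi\}$ for some $g$ and some $n\ge1$.

Choose $C$ so that every element of $\Sigma^{-1}$ is $T^aU^yS^x$ with $|x|,|y|,|a|\le C$. Then
\[\sum_{\omega\in\Omega^+}|\{h\in\Sigma:h\omega\in\Omega\}|=|\Sigma||\Omega|,\]
so one summand is at least $\delta|\Sigma|$. For the resulting $n$ and $(u,v)=g\omega$, we have $(u+nxv+n^2yw,\,v+naw)\in\Omega$ for all $(x,y,a)\in\Phi$. The projective map $(x,y)\mapsto\langle u+nxv+n^2yw\rangle$ therefore sends every incidence of $(P_0,\cL_0)$ to an edge of $X$.
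\end{proof}

It remains to find $\Omega$ with a density that does not depend on $C$. A general box need not resemble an orbit of the Heisenberg group, so we average over many sublattices.

\begin{lemma}\label{lem-omega}
Let $X$ be tight of order $k$, with all its points in a box as in Theorem~\ref{thm-box}. There is $\delta>0$ such that, for every fixed $C$ and some arbitrarily large $k$, there are $w$ and $\Omega$ as in Lemma~\ref{lem-heis}.
\end{lemma}
\begin{proof}
Implied constants do not depend on $C$ unless indicated. Let $\cB=(\cO^3,B)$ be the box, so $\vol\cB\asymp k^3$. Enlarging it, we fix a nearly primitive representative $\bp\in\cB$ of each point $p$. By (B4) and (B1), the lines with $\vol(\cB\cap\ell)>Wk$ are concurrent or number $O(k^3/W^3)$. We delete them for a large constant $W$. We also delete the points with third coordinate $0$, and then vertices of low degree. Now all degrees are $\gtrsim k$, and $\vol(\cB\cap\ell)\asymp k$ for every line.

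\emph{Case 1: $R_3$ is bounded.} Enlarging $\cB$ again, we rescale the vectors $\bp$ to have the same third coordinate. Let $\Pi$ be the plane $\alpha_3=0$. For each line $\ell$, differences of these vectors give $\gtrsim k$ elements of $2\cB\cap\ell\cap\Pi$. By (B1), $\ell$ contains a nonzero element $v_\ell$ of $\mathcal V=ck^{-1/D}\cB\cap\Pi$, for a constant $c$. The vectors $v_\ell$ span $\Pi$, so $|2\mathcal V|\lesssim k$. Take $w=(1,0,0)$, and let $\Omega$ consist of the pairs $(\bp,v_\ell)$ for edges $(p,\ell)$ with $w\notin\ell$. Then $|\Omega|\gtrsim k^4$. Since $R_1\gtrsim k^{3/(2D)}$, we have $\Omega^+\subseteq3\cB\times2\mathcal V$ for large $k$. Thus $|\Omega^+|\lesssim k^4$.

\emph{Case 2: $R_3\to\infty$.} For a point $p$ and an ideal $\fm$, the lattice
\[\Gamma(p,\fm)=(p\cap\cO^3)+\fm\cO^3\]
has index $(\Nm\fm)^2$ in $\cO^3$ and depends only on $p$ modulo $\fm$. For an edge $(p,\ell)$ and $v\in(\ell\cap\cO^3)\setminus p$, let $\fm(p,v)$ be the smallest ideal with $v\in\Gamma(p,\fm)$. Its norm is the index of $(p\cap\cO^3)+\cO v$ in $\ell\cap\cO^3$. Put $\mu=k/C^D$. Call $(p,\ell,v)$ \emph{admissible} if $v\in C^{-1}\cB$, the third coordinate of $v$ is nonzero, and $\Nm\fm(p,v)\asymp\mu$.

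We claim that there are $\gtrsim k^5/C^{2D}$ admissible triples. Apply (B2) to $\cB\cap\ell$ to get a basis $z_1,z_2\in\cO^3$ with widths $n_1\ge n_2\gtrsim1$ and $(n_1n_2)^D\asymp k$. Write $\bp=\gamma_1z_1+\gamma_2z_2$. By (B1), only $O(\eta k)$ elements of the section have $\gamma_2\ne0$ and some conjugate of $\gamma_2$ smaller than $\eta n_2$ in absolute value. So for half of the edges at $\ell$, all conjugates of $\gamma_2$ have size $\asymp n_2$. For such an edge, take $v=\beta_1z_1+\beta_2z_2$ with $\beta_i\in\cO$. We require all conjugates of $\beta_1$ to have size between $cn_1/(2C)$ and $cn_1/C$, and $\|\beta_2\|\le c'n_2/C$. Here $c$ is a small constant and $c'$ is much smaller. There are $\gtrsim k/C^{2D}$ choices, and each has
\[\Nm\fm(p,v)\asymp|\Nm(\gamma_1\beta_2-\gamma_2\beta_1)|\asymp\mu.\]

To handle the third coordinate, fix $\eta>0$ and consider the lines $\ell$ with $|\cB\cap\ell\cap\Pi|\ge\eta k$. As $|2\cB\cap\ell|\lesssim k$, the third coordinate takes $O(1/\eta)$ values on $\cB\cap\ell$. Group the points by this coordinate, in classes of size $O(k^3/R_3^D)$. Applying~\eqref{ST} to each class and then H\"older's inequality, we see that these lines meet $O_\eta(k^4R_3^{-D/3}+k^3)=o(k^4)$ edges. Taking $\eta$ much smaller than $C^{-2D}$ proves the claim.

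Let $\Gamma$ range over the lattices $\Gamma(p,\fm)$ with $\Nm\fm\asymp\mu$. Let $\nu(\Gamma)$ count the vectors of $\Gamma\cap3C^{-1}B$ with nonzero third coordinate. Given such a vector $v$ and $\fm$, let $\fd$ be the ideal generated by $\fm$ and the coordinates of $v$. The condition $v\in\Gamma(p,\fm)$ determines $p$ modulo $\fm\fd^{-1}$, which leaves $\lesssim(\Nm\fd)^{5/2}$ lattices. For a given $\fd$, there are $\lesssim\mu/\Nm\fd$ choices of $\fm$. There are also $\lesssim k^3C^{-3D}(\Nm\fd)^{-3}$ choices of $v$, by (B1), because the shortest side of the box contains a nonzero element of $\fd$. Summing over $\fd$ gives
\begin{equation}\label{eq-nu}
\sum_\Gamma\nu(\Gamma)\lesssim k^3\mu/C^{3D}.
\end{equation}

For large $k$, (B1) gives a nonzero $w_\Gamma\in\Gamma\cap C^{-2}B$. Assign each admissible triple to $\Gamma=\Gamma(p,\fm(p,v))$, and discard it if $w_\Gamma\in\ell$. This discards only $O_C(k^4)$ triples. Indeed, those with $w_\Gamma\in p$ are determined by $(\Gamma,v)$ and are counted by~\eqref{eq-nu}. For the others, $p$ and $\fm$ determine $\ell$, and $v$ lies in a section of volume $O(k/\mu)$ that is spanned by its elements.

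By the claim and~\eqref{eq-nu}, some $\Gamma$ receives a nonempty set $\Omega$ of pairs $(\bp,v)$ with
\[|\Omega|\gtrsim\frac{k^2C^D}{\mu}\,\nu(\Gamma)=\frac{k^3}{\mu^2}\,\nu(\Gamma).\]
With $w=w_\Gamma$, we have $\Omega^+\subseteq(\Gamma\cap3B)\times(\Gamma\cap2C^{-1}B)$. The first factor has $\lesssim k^3/\mu^2$ elements by (B1). The second has at most $2\nu(\Gamma)$ elements, since its vectors in $\Pi$ can be translated by one admissible $v$. Hence $|\Omega^+|\lesssim|\Omega|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose that there are counterexamples with $C\to\infty$. Write $m=r^2s$ and $n=rs^2$. By~\eqref{ST}, $k=\min(r,s)\to\infty$. Lemma~\ref{lem-cells} with $t=k$ gives a tight subgraph of order $k$. Theorem~\ref{thm-box} and Lemmas~\ref{lem-omega} and~\ref{lem-heis} then give a projective image of $(P_0,\cL_0)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-char}]
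Rational configurations satisfy the conjecture by Theorem~\ref{thm-main}. For the converse we use the observation from~\cite{BF,SolPerles}. The $2r^2s$ points of $[r]\times[2rs]$ and the $rs^2$ lines $y=ax+b$ with $a\in[s]$ and $b\in[rs]$ have $r^2s^2$ incidences, and all their subconfigurations are rational.

Solymosi~\cite{SolPerles} proved that any set of at most eight real points has a rational realization with the same collinear triples. Lines through at most one of the points can then be chosen rational as well. The statement for eight lines follows by duality.
\end{proof}

\section{Proof of Theorem~\ref{thm-box}}\label{sec-box}

We first show that a well-connected tight graph is defined over a fixed number field. We then find a box for the edges at each vertex, and glue these boxes together with a small loss. Finally, we remove the loss by sampling.

We use the Pl\"unnecke--Ruzsa inequalities, Ruzsa's triangle inequality and covering lemma, and the Balog--Szemer\'edi--Gowers theorem~\cite[Chapters~2 and~6]{TV}. We need the last one in the following form. If $|B_1|,|B_2|\le N$ and at least $N^2/\Lambda$ pairs of $B_1\times B_2$ have at most $\Lambda N$ distinct sums, then at least $N^2/(2\Lambda)^{O(1)}$ of these pairs lie in a product $B_1'\times B_2'$ with $|B_1'+B_2'|\le(2\Lambda)^{O(1)}N$.

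\subsection{Expanders}

Let $K$ exceed a large absolute constant. A \emph{$K$-expander of order $t$} is a nonempty graph with at most $Kt^3$ vertices and minimum degree at least $t/K$, in which every cut with at least $K^{-20}t^3$ vertices on each side has at least $K^{-30}t^4$ edges.

A graph with at most $K_0t^3\le Kt^3$ vertices splits into vertex-disjoint $K$-expanders after the deletion of $O(K_0t^4/K)$ edges. To see this, repeatedly delete vertices of low degree and cuts that violate the definition. Charge each cut to the vertices of its smaller side. A vertex is charged at most $K^{-10}t$ each time, and $O(\log K)$ times in total. When we split the cells of Lemma~\ref{lem-cells} in this way, we call the expanders \emph{pieces}.

A \emph{round} adds to a set of vertices all vertices that have at least two neighbors in it. A coordinate vector of a new vertex is the cross product of two old ones.

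\begin{lemma}\label{lem-gen}
In a $K$-expander of order $t\ge K^{100}$, any $t^{5/2}$ vertices generate all vertices in $K^{O(1)}+O(\log\log t)$ rounds.
\end{lemma}
\begin{proof}
After $i$ rounds, suppose that $\mu_it^3$ vertices are generated and $\nu_it^3$ are not. All but $Kt^3$ of the edges at generated vertices have both ends generated one round later. So~\eqref{ST} gives $\mu_i/K\lesssim\mu_{i+1}^{4/3}$, and $\mu_{i+1}\ge\mu_i^{0.9}$ while $\mu_i\le K^{-20}$. While $\mu_i,\nu_i\ge K^{-20}$, the cut condition and~\eqref{ST} give $\mu_{i+1}\ge\mu_i+K^{-O(1)}$. Finally, a vertex missing after round $i+1$ has all but at most one of its neighbors missing after round $i$. Thus $\nu_{i+1}/K\lesssim\nu_i^{4/3}$, and $\nu_{i+1}\le\nu_i^{1.1}$ once $\nu_i\le K^{-20}$.
\end{proof}

\subsection{The field of definition}

Fix finitely many generators of a field of characteristic zero. An element has \emph{complexity} at most $H$ if it is an integer polynomial in the generators with degree at most $H$ and coefficients at most $e^H$ in absolute value. The middle of the next proof is the sum-product argument of Bourgain, Katz and Tao~\cite{BKT}, carried out in a ring as in~\cite{Tao}.

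\begin{lemma}\label{lem-subfield}
Let $F$ be a fixed finitely generated subfield of a real closed field. Let $X$ be graphs over $F$ with at most $k^{3+o(1)}$ vertices, at least $k^{4-o(1)}$ edges, and homogeneous coordinates of complexity $k^{o(1)}$. Suppose that
\begin{enumerate}[(a)]
\item $F$ is not a number field, or
\item $F$ is a number field and, at each point, the cross-ratios of the adjacent lines lie in a fixed proper subfield $F'$.
\end{enumerate}
Then, in suitable projective coordinates over $F$, some $k^{3-o(1)}$ points of $X$ are defined over a proper subfield $F_0$.
\end{lemma}
\begin{proof}
Note that~\eqref{ST} holds in every real closed field. In this proof, $\approx$, $\lessapprox$ and $\gtrapprox$ hide factors $k^{o(1)}$. Given boundedly many partitions of the edges, we can keep $\approx k^4$ edges so that the nonempty classes of each partition have sizes $\approx$ one another. To do so, pigeonhole the class sizes dyadically and then repeatedly delete depleted classes. We call this \emph{regularizing}. We first regularize so that all degrees are $\approx k$.

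If a regular partition has $N$ classes, each point meets at most $a\le\sqrt k$ of them, and each line meets at most $b\le\sqrt k$ of them, then
\begin{equation}\label{eq-part}
N\lessapprox a^2b^2.
\end{equation}
This follows by applying~\eqref{ST} to a class with $\lessapprox ak^3/N$ points and $\lessapprox bk^3/N$ lines.

\emph{Reduction to a finite ring.} In case (a), the generators lie in a ring $\mathcal R=\Z[t_1,\dots,t_d,\theta,1/g]$. Here the $t_i$ are algebraically independent, $\theta$ is integral over $\Z[t]$, and $g\in\Z[t]$ is divisible by the discriminant of $\theta$. In case (b), we take such a ring, with $d=0$, for the Galois closure of $F$.

Let $Q=k^{1/10}$. Choose a uniformly random homomorphism $\phi\colon\mathcal R\to\F_q$ with $q\in[Q,2Q]$ prime. There are $\gtrsim Q^{d+1}/\log Q$ choices, by the theorems of Lang--Weil and Chebotarev. A nonzero element of complexity $H$ is sent to $0$ with probability $O(H\log Q/Q)$. Indeed, the numerator of its norm is a nonzero polynomial in $t$ of complexity $O(H)$. It vanishes identically modulo $O(H)$ primes, and has $O(Hq^{d-1})$ zeros modulo any other prime.

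In case (a), let $A=\Z[\epsilon]/(q,\epsilon)^2$, $\partial=\partial/\partial t_1$ and $F_0=\ker\partial$. Lift $\phi$ to $\tilde\phi\colon\mathcal R\to\Z/q^2$ by Hensel's lemma, and put $\bar x=\tilde\phi(x)+\epsilon\phi(\partial x)$. In case (b), choose distinct embeddings $\sigma,\tau$ of $F$ that agree on $F'$. Let $A=\F_q\times\F_q$, $F_0=\{x:\sigma x=\tau x\}$ and $\bar x=(\phi\sigma x,\phi\tau x)$. In both cases $x\mapsto\bar x$ is a ring homomorphism. The image $S$ of $\Z$ has index $q$ in $A$, so it is the only proper subring. Two points or two lines over $A$ are \emph{transversal} if they differ modulo each maximal ideal.

The \emph{invariants} of five points in general position are the affine coordinates of the fifth in the frame given by the first four. They are ratios of products of determinants. By Markov's inequality we can fix $\phi$ so that each of the following occurs with frequency $\lessapprox1/q$:
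\begin{itemize}
\item the vector of a vertex vanishes modulo a maximal ideal;
\item two neighbors of a vertex are not transversal;
\item five points have a determinant that does not reduce to a unit, or an invariant outside $F_0$ that reduces into $S$.
\end{itemize}
Delete the vertices of the first kind, and the edges that are in too many pairs of the second kind. Now each vertex has $\lessapprox k/q$ neighbors in any one residue class modulo a maximal ideal.

Regularize with respect to $p$, $\ell$, $\bar p$, $\bar\ell$ and $(\bar p,\bar\ell)$. Suppose that the reduced graph has $m$ points of degree $\approx s$ and $n$ lines of degree $\approx r$. In this graph too, a residue class contains a fraction $\lessapprox1/q$ of any neighborhood. Two transversal points determine their line, so $m\gtrapprox rs$, and dually $n\gtrapprox rs$. By~\eqref{eq-part}, $m\lessapprox r^2$ and $n\lessapprox s^2$. Hence $r\approx s\approx T$ and $m\approx n\approx T^2$ for some $T$.

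\emph{Finding a subring.} Fix a line $\ell_0$ of the reduced graph and send it to infinity. For a neighbor $p$ of $\ell_0$, let $G_p$ be the set of points transversal to $p$ that are joined to $p$ by a line transversal to $\ell_0$. This is a set of $\approx T^2$ affine points, covered by $\approx T$ lines through $p$. By H\"older's inequality, $\approx T^3$ pairwise transversal triples satisfy $|G_{p_1}\cap G_{p_2}\cap G_{p_3}|\approx T^2$.

Fix a popular pair $p_1,p_2$ and make them the directions of the axes. Then $G=G_{p_1}\cap G_{p_2}$ lies in a product $B_1\times B_2$ with $|B_i|\approx T$. For $\approx T$ units $\xi$, the form $x+\xi y$ takes $\lessapprox T$ values on some $\approx T^2$ points of $G$. The Balog--Szemer\'edi--Gowers theorem gives products $B_{1,\xi}\times B_{2,\xi}$, each containing $\approx T^2$ points of $G$, with $|B_{1,\xi}+\xi B_{2,\xi}|\approx T$. By Cauchy--Schwarz, the product for some $\xi_0$ meets those for $\approx T$ values of $\xi$ in $\approx T^2$ elements each. Let $\Xi$ be the set of these ratios $\xi/\xi_0$, and let $B=B_{2,\xi_0}$. The triangle inequality gives $|B+B|\approx|B+\zeta B|\approx T$ for $\zeta\in\Xi$. So $\zeta B$ is covered by $k^{o(1)}$ translates of $B-B$. For bounded $j$, this property passes to the set $\Xi_j$ of ring expressions with at most $j$ entries from $\Xi\cup\{0,1\}$.

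Some bounded $\Xi_j$ is the whole subring $S'$ generated by $\Xi$. Indeed, $\Xi$ has more than $q^{3/4}$ residues modulo each maximal ideal, so $\Xi\Xi+\Xi\Xi$ covers all nonzero residues~\cite{HI}. Fix a maximal ideal $\fm$. It is annihilated by a maximal ideal, so $Az=\Xi_4z$ for $z\in\fm$. As $\fm$ has length at most two, the ideal $I_j$ generated by $\Xi_j\cap\fm$ lies in $\Xi_{2j+8}$, and $I_{3j}=I_j$ for some bounded $j\ge4$. Then $\Xi_j+I_j$ is closed under the ring operations.

Thus, for each $\zeta\in S'$, the equation $b_1-b_2=\zeta(b_3-b_4)$ has $\gtrapprox T^3$ solutions in $B$. In only $\lessapprox T^3/q$ of them is $b_3-b_4$ a non-unit. Averaging over $\zeta$, we find $b_2$ and a unit $b$ with $|B\cap(b_2+bS')|\gtrapprox|S'|$. Since $|S'|\ge|\Xi|$, we get $T\approx|S'|$.

\emph{The subring is proper.} In case (b), the cross-ratio with three pairwise transversal lines has the same value under $\phi\sigma$ and $\phi\tau$. So the lines adjacent to a point of $X$ have at most $q+1$ reductions. By~\eqref{eq-part}, $T^2\approx n\lessapprox q^2$, and hence $S'\ne A$.

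In case (a), suppose that $S'=A$. Then there are $\approx q^9$ reduced edges. All but $O(q^8)$ of them consist of an affine point $(x,y)$ and a line $y=ax+c$. Let $x_0,a_0\in\{0,\dots,q-1\}$ be the residues of $x$ and $a$, and partition the edges according to $(x_0,a_0,y-a_0x)$. A class contains at most $q^4$ reduced edges, so there are $\gtrapprox q^5$ classes even after regularizing. However, $(a-a_0)(x-x_0)=0$, so $y-a_0x=c+(a-a_0)x_0$. Hence every point and every line meets at most $q$ classes. This contradicts~\eqref{eq-part}.

So $S'=S$. The sumset bounds now show that $B$ meets $k^{o(1)}$ cosets of $bS$ and that $B_{1,\xi_0}$ meets $k^{o(1)}$ cosets of $\xi_0bS$. Therefore $\approx k^3$ points of $X$ reduce into one affine image of $S^2$. By the choice of $\phi$, most $5$-tuples of these points have their invariants in $F_0$. Fixing the first four points completes the proof.
\end{proof}

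We apply the lemma to a chain of overlapping pieces. Sarkar~\cite{Sar} also combines rigidity, overlapping subconfigurations and finite fields, for a different problem.

\begin{lemma}\label{lem-rigid}
For every $K$ there are a number field $F\subset\R$ and a constant $C$ such that every $K$-expander of order $k\ge C$ is projectively equivalent to one over $F$ whose vertices have logarithmic height at most $\exp((\log\log k)^C)$.
\end{lemma}
\begin{proof}
Let $Z$ be such an expander. It has $\gtrsim k^4$ edges by~\eqref{ST}. Put $t_j=2^{1.1^j}$, and let $t_J\le k<t_{J+1}$. For each $j_0\le j\le J$, split $Z$ into pieces that are $j^2$-expanders of order $t_j$. This misses $O(k^4/j^2)$ edges.

Consider the intersections of pieces of levels $j$ and $j+1$. Cells meet each vertex in intervals, so the numbers of vertices of these intersections add up to $O(k^4/t_j)$. By~\eqref{ST}, the intersections with fewer than $t_j^{11/4}=t_{j+1}^{5/2}$ vertices contain $O(k^4t_j^{-1/12})$ edges in total. If $j_0=j_0(K)$ is large, some edge avoids all these exceptions. Its pieces $Z_{j_0},\dots,Z_J$, followed by $Z$, form a chain in which consecutive members generate each other by Lemma~\ref{lem-gen}. In particular, $Z_{j_0}$ generates $Z_j$ in $j^{O(1)}$ rounds. Choose coordinates in which four points of $Z_{j_0}$ form the standard frame.

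Suppose that the lemma fails. Take a sequence of counterexamples for $C\to\infty$ and for fields that exhaust the real algebraic numbers. An ultraproduct of their chains is an infinite chain $(Z_j)_{j\ge j_0}$ of finite expanders over a real closed field. Let $F$ be generated by the coordinate ratios of $Z_{j_0}$. Then $Z_j$ has coordinates of complexity $2^{j^{O(1)}}=t_j^{o(1)}$ in $F$.

If $F$ were not a number field, Lemma~\ref{lem-subfield}(a) would give coordinates in which $t_j^{5/2}$ points of some $Z_j$ are defined over a proper subfield $F_0$. Generating down the chain, the same would hold for all of $Z_{j_0}$, including the standard frame. This gives $F\subseteq F_0$, a contradiction.

So $F$ is a number field, and infinitely many counterexamples have the same first piece $Z_{j_0}$. They are generated from it in $(\log\log k)^{O(1)}$ rounds. A round at most doubles the logarithmic height, up to an additive constant. So almost all of them are not counterexamples after all.
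\end{proof}

Call a sequence $X$ \emph{standard} if it consists of $K$-expanders of order $k\to\infty$, with $K$ fixed and all degrees $O(k)$, such that four points form the standard frame and the coordinate ratios generate a fixed number field $F$. By Lemma~\ref{lem-rigid}, every tight sequence contains a standard one, up to projective transformations. Its logarithmic heights are at most $H=\exp((\log\log k)^{O(1)})$.

\subsection{The edges at one point}

Let $X$ be standard. Call a quantity $\Lambda$ \emph{small} if $\log\log\Lambda\le(\log\log\log k)^{O(1)}$. Then $\log\Lambda=(\log k)^{o(1)}$. The numbers $H$ and $\log k$ are small. If $\Lambda$ is small, so are $\Lambda^{\log\log k}$ and $\exp\exp((\log\log\Lambda)^{O(1)})$. The symbols $\preceq$, $\succeq$ and $\simeq$ hide small factors, uniformly over vertices and edges. An element of $F$ is \emph{simple} if its multiplicative height is small. For a given bound, the number of simple elements is small.

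Fix a vector $\bp\in F^3$ for each point $p$. For an edge $f=(p,\ell)$, let $(p',\ell)$ and $(p'',\ell)$ be the next two edges at $\ell$, called its \emph{successors}. Let $u_f$ be the unique vector on $p'$ such that $u_f-\bp$ lies on $p''$. This definition commutes with linear maps. Dually, we fix vectors $\bl$ for the lines and define $u_f^*$ from the next two edges at $p$.

We use a theorem of Sanders~\cite[Theorem~1.1]{San}. If $A$ lies in a torsion-free abelian group and $|A+A|\le\Lambda|A|$, then $2A-2A$ contains a proper symmetric generalized arithmetic progression of rank $O(\log^62\Lambda)$ and size at least $\exp(-O(\log^72\Lambda))|A|$.

\begin{lemma}\label{lem-pencil}
For fixed $\varepsilon>0$, all but $O(\varepsilon k^4)$ edges of $X$ can be divided into \emph{parts} as follows. Each part consists of $\succeq k$ edges $f$ at one point $p$, and the vectors $\bp$ and $u_f$ are elements of one body of volume $\preceq k$.
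\end{lemma}
\begin{proof}
\emph{Pieces modulo a prime.} Let $M\to\infty$ be small. Let $\fq$ be a random prime ideal of degree one with norm $q\in[k/M,2k/M]$. Two distinct points, or two distinct lines, are congruent modulo $O(H)$ such primes. So for all but a fraction $o(1)$ of the primes, we can delete $o(k^4)$ edges so that each vertex has at most $k^{0.1}$ neighbors in any residue class.

The residue classes with more than $k^3q^{-3/2}$ points meet $o(k^4)$ of the remaining edges. Otherwise these edges would contain a subgraph of minimum degree $\gtrsim k$. Its paths of length two from one point would reach $\gtrsim k^{1.8}$ such classes, but there are only $O(q^{3/2})$. We delete these classes, and do the same for lines.

For a residue class $z$ of lines, let $L_z$ be its lines and $P_z$ their neighbors. The incidence matrix of the plane over $\F_q$ has second singular value $\sqrt q$; see~\cite{Vinh}. Applying this to the vectors of class sizes gives $\sum_z|P_z||L_z|\lesssim k^6/q$. We also have $\sum_z|P_z|\lesssim qk^3$. By~\eqref{ST} and H\"older's inequality, any $\eta q^2$ classes $z$ meet $O(\eta^{1/3}k^4+qk^3)$ edges. So, apart from $\varepsilon k^4$ edges, we may assume that $|P_z|\lesssim k^2M$ and $|L_z|\lesssim kM^2$. From here on, constants may depend on $\varepsilon$ but not on $M$.

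Apply Lemma~\ref{lem-cells} to each class with $r=k$ and $s=t=M$. Split the cells into $K'$-expanders, for a large constant $K'$. All but a fraction $O(\varepsilon)$ of the edges lie in a piece together with their successors. A \emph{block} is the set of these edges that have a given point and a given piece. There are $\lesssim k^4/M$ blocks. By Lemma~\ref{lem-rigid} applied to the piece, the vectors $u_1,u_2,u_3$ of any three edges in a block at $p$ satisfy
\begin{equation}\label{eq-rel}
u_3=au_1+bu_2+c\,\bp\qquad\text{with $a,b,c$ simple and $ab\ne0$.}
\end{equation}

Call an edge \emph{$M$-good} if, for at least half of the primes, it lies in a block and its point has at most $Ck/M$ blocks. For a large constant $C$, all but a fraction $O(\varepsilon)$ of the edges are $M$-good. Suppose that $A$ is a set of at least $k/\Lambda$ such edges at $p$, and that $M=8Cm\Lambda$. For a third of the primes, at most $Ck/M$ blocks cover a quarter of $A$. Cutting these blocks into sets of size $m$ gives the following.
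\begin{itemize}
\item[$(*)$] There is a family of $\gtrsim k^2/(m^2\Lambda^2\log k)$ subsets of $A$ of size $m$, each contained in a block, such that each pair lies in $O(H)$ of them.
\end{itemize}

\emph{A progression.} We identify edges at $p$ with their vectors $u_f$. First use $(*)$ with $m=3$ and $\Lambda=\log k$. One relation~\eqref{eq-rel} then holds for $\succeq k^2$ pairs $(u_1,u_2)$. The theorems of Balog--Szemer\'edi--Gowers and Sanders give a small $\Lambda_0$, independent of $p$ and $A$, and a set $A_1\subseteq A$ of at least $k/\Lambda_0$ vectors in a translate $g_0+G$ of a progression
\[G=\Big\{\sum_{i=1}^dn_ig_i:|n_i|\le N_i\Big\},\qquad d\le\log\Lambda_0,\quad|G|\le\Lambda_0k.\]

\emph{Reducing the rank.} Now use $(*)$ for $A_1$, with $\Lambda=\Lambda_0$ and $m=\lceil\Lambda_0^2H\log^2k\rceil$. To allow this, we start with edges that are good for both values of $M$. Since the number of simple triples $(a,b,c)$ is small, we can keep half of the $m$-sets so that every relation~\eqref{eq-rel} occurring in them holds for $\succeq k^2$ triples of $A_1$. Let $F'$ be the field generated by the coefficients $a,b$ of these relations.

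Let $\pi\colon F^{d+2}\to F^3$ send the basis vectors to $g_1,\dots,g_d,g_0,\bp$. Lift each $u\in A_1$ to $\hat u=(n_1,\dots,n_d,1,0)$, and lift $\bp$ to the last basis vector $\hat\bp$. Let $W_0\subseteq\ker\pi$ be spanned by the vectors $\hat u_3-a\hat u_1-b\hat u_2-c\hat\bp$ from the remaining $m$-sets.

In the projective space of $F^{d+2}/(W_0+F\hat\bp)$, the elements of $A_1$ give distinct points, and each remaining $m$-set is collinear. These sets cover $\gtrsim k^2(\log k)/m$ pairs. By~\eqref{ST}, applied after a generic projection, lines with between $m$ and $k/m$ points cover only $O(k^2/m)$ pairs. So a set $A_2$ of at least $k/m$ of the points is collinear. Thus $\hat\bp$ and the lifts of $A_2$ span a three-dimensional space modulo $W_0$, which $\pi$ maps isomorphically onto $F^3$. As $W_0+F\hat\bp$ is defined over $F'$, the cross-ratios of the lines in $A_2$ lie in $F'$.

At each point, we remove such parts $A_2$ until fewer than $k/\log k$ good edges remain. The parts with $F'\ne F$ cover $o(k^4)$ edges. Otherwise we could fix $F'$, keep one part at each point, and apply Lemmas~\ref{lem-subfield}(b) and~\ref{lem-gen}. Then $X$ would be defined over a proper subfield of $F$. We discard these parts.

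\emph{The body.} Let $F'=F$. Fixing $u_2$ in a remaining relation shows that $G$ meets a translate of $aG$ in $\succeq k$ elements. So $aG$ is covered by a small number of translates of $G$. The same holds for $bG$, and for products of boundedly many such coefficients. Some of these products form a $\Q$-basis of $F$ consisting of simple elements.

Let $\cB$ be the box in $\cO^{d+2}$ with widths $TN_1,\dots,TN_d,T,T$. Here $T$ is small, and large enough that $W_0$ is spanned by elements of $\cB$. Expanding the coordinates in the above basis shows that the elements of $\cB$ have $\preceq k$ images under $\pi$. Let $W\supseteq W_0$ be spanned by the elements of $2\cB$ in $\ker\pi$. Then $|\cB|\preceq k\,|2\cB\cap W|$. Since $d^{O(d)}$ is small, (B1) and (B3) give $\vol(\cB/W)\preceq k$, and hence $|\cB/W|\preceq k$. The section of $\cB/W$ by our three-dimensional space, mapped to $F^3$ by $\pi$, is the required body.
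\end{proof}

\subsection{Gluing the bodies}

\begin{lemma}\label{lem-weak}
If $X$ is standard, then some body in $F^3$ of volume $\preceq k^3$ represents $\succeq k^3$ points of $X$.
\end{lemma}
\begin{proof}
Let $v_0$ be the place given by $F\subset\R$. A body defines a norm at each place $v$, and so does a basis, by taking the largest coordinate. We normalize absolute values and norms so that the product formula holds. Two systems of norms are \emph{close} if
\[\prod_{v\ne v_0}\frac{\sup_x\|x\|_v'/\|x\|_v}{\inf_x\|x\|'_v/\|x\|_v}\preceq1.\]
Closeness is preserved by duality and along chains of length $O(\log\log k)$.

We will twice use that a subgraph with $\succeq k^4$ edges contains one with $\succeq k^4$ edges and diameter $O(\log\log k)$. To see this, pass to minimum degree $k/\Lambda$, with $\Lambda$ small. By~\eqref{ST}, the sizes $\mu_ik^3$ of the balls around a vertex satisfy $\mu_{i+1}\gtrsim(\mu_i/\Lambda)^{3/4}$.

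Apply Lemma~\ref{lem-pencil} and its dual. Also split $X$ itself into pieces of small order $M$, with a large fixed expander constant. Half of the edges lie in parts of both kinds, and in a piece together with their successors of both kinds. Among these, keep the edges in one random part at each vertex. This gives a graph $X'$ with $\succeq k^4$ edges, where the bound does not depend on $M$. Its vertices have bodies $\cB_p$ and $\cB_\ell$ of volume $\preceq k$.

For $f=(p,\ell)\in X'$, let $f'$ be the next edge of $X'$ at $p$, and put $g_f=(\bp,u_f,u_{f'})$. Let $\delta_v(f)\le1$ be $|\det g_f|_v$ divided by the largest such value for three vectors in the unit ball of $\cB_p$ at $v$. The product formula gives
\begin{equation}\label{eq-delta}
\prod_v\delta_v(f)\asymp1/\vol\cB_p\succeq1/k.
\end{equation}
For suitable signs, the tetrahedra with vertices $0,\bp,\pm u_f,\pm u_{f'}$ have disjoint interiors in the unit ball at $v_0$. So the sum of $\delta_{v_0}(f)$ over the edges at $p$ is $O(1)$. For a suitable small $M$, nine tenths of the edges $f\in X'$ therefore have $\delta_{v_0}(f)\preceq1/k$ and lie in the same piece as $f'\neq f$. For these edges, \eqref{eq-delta} gives $\prod_{v\ne v_0}\delta_v(f)\succeq1$. By Cramer's rule, $g_f$ is close to $\cB_p$.

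Keep the edges that also satisfy the dual conditions, for the dual basis $g_f^*$. By Lemma~\ref{lem-rigid}, the matrix of pairings between $g_f$ and $g_f^*$ is a scalar multiple of an invertible matrix with simple entries. So $\cB_p$ is close to the dual of $\cB_\ell$. Pass to a subgraph of diameter $O(\log\log k)$ and use one of its bases $g_f$ as coordinates. Now all its bases $g_f$ and $g_f^*$ are close to the standard ones.

After deleting $O(k^3)$ edges and rescaling, we may write $\bp=(x,y,1)$ and $\bl=(a,-1,b)$. Let $h(u)=\prod_{v\ne v_0}\|u\|_v$ for the standard norms. As $h(\bp)$ and $h(\bl)$ lie in $[1,e^{O(H)}]$, we may assume that $h(\bp)\asymp\kappa$ and $h(\bl)\asymp\rho$ for all vertices. Closeness and the product formula give
\[h(\bp\times u_f)\simeq\kappa^2,\qquad|\det g_f|_{v_0}\simeq\kappa^{-3}.\]
Thus $\bp\times u_f=\lambda_f\bl$ with $|\lambda_f|_{v_0}\simeq\rho/\kappa^2$. By~\eqref{eq-delta}, $\delta_{v_0}(f)\succeq1/k$. So any two remaining edges $f,e$ at $p$, with slopes $a,a'$, satisfy
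\[|\lambda_f\lambda_e(a-a')|_{v_0}=|\det(\bp,u_f,u_e)|_{v_0}\preceq k\kappa^{-3}.\]
Hence $|a-a'|\preceq\beta:=k\kappa/\rho^2$. Dually, two neighbors of a line satisfy $|x-x'|\preceq\alpha:=k\rho/\kappa^2$.

Pass again to a subgraph of diameter $O(\log\log k)$, and let one of its edges have point $(x_0,y_0)$ and slope $a_0$. Following paths, we find that all its points satisfy
\[|x-x_0|\preceq\alpha,\qquad|y-y_0-a_0(x-x_0)|\preceq\alpha\beta.\]
So their vectors $\bp$ lie in a symmetric convex subset of $\R^3$ of volume $\preceq\alpha^2\beta=k^3/\kappa^3$. Dilate this set by a large constant times $\kappa$ and use it as the unit ball at $v_0$, with the standard norms elsewhere. This body has volume $\preceq k^3$. It represents all these points, by (B1) applied to its one-dimensional sections.
\end{proof}

\subsection{Removing the loss}

\begin{proof}[Proof of Theorem~\ref{thm-box}]
Take a standard subgraph $X$. Let $E\ge10$ be the least integer such that some body of volume at most $Ek^3$ represents at least $k^3/E$ points of $X$. If $E$ is bounded, we are done by (B2). So suppose that $E\to\infty$. Lemma~\ref{lem-weak} gives $\log E\le(\log k)^{o(1)}$. We will apply the same lemma to a much smaller sample of $X$ and obtain $\log E\le(\log E)^{o(1)}$, a contradiction.

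\emph{A tight graph inside a body.} Start with the represented points. Given a set of $\mu k^3$ vertices on one side, pass to the vertices with at least $c\mu k$ neighbors in it, for a small constant $c$. They receive half of its edges, so by~\eqref{ST} there are $\gtrsim\mu^{1/2}k^3$ of them. If the old set is represented in a body of volume $E'k^3$, then (B4) represents the new set in a dilate of the dual body of volume $O(E'^2\mu^{-3}k^3)$. After $O(\log\log E)$ steps we obtain a tight graph $Y$. Its points and its lines are represented in bodies $\cB$ and $\cB^*$, which have dual lattices and volumes at most $E_1k^3$. Here $E\le E_1\le\exp((\log E)^{O(1)})=k^{o(1)}$.

Call two bodies \emph{near} if both volumes are at most $E_1^2$ times the volume of their intersection. Counting lattices and discretizing ellipsoids gives $E_1^{O(1)}$ bodies such that every body near $\cB$ is contained in one of them of comparable volume. Our \emph{test sets} are the sets of points of $Y$ represented by these bodies, the set of all points, and the set of all lines.

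\emph{One sampling step.} We maintain a subgraph, parameters $r,s$, and bodies of volumes at most $E_1r^2s$ and $E_1rs^2$ that represent its points and lines. Initially $r=s=k$. The \emph{density} of a set of points, lines or edges is its size within the current subgraph, divided by $r^2s$, $rs^2$ or $r^2s^2$, respectively.

Let $Q\le\min(r,s)^{1/(5D)}$ exceed a large fixed power of $E_1$. We claim that, for some prime $q\in[Q,2Q]$, we can replace $r$ by $r/q$ so that the densities of test sets increase by $O(Q^{-0.1})$ at most, and the density of edges decreases by $O(Q^{-0.1})$ at most.

Apply (B2) to the body of points. The points are covered by $O(R_2^{2D})$ concurrent lines, so $R_2^{2D}\gtrsim r$ and $R_2\ge Q^2$. Delete the points with $\alpha_3=0$. Choose $\fq$ at random from $\gtrsim Q/\log Q$ prime ideals of degree one, with distinct norms $q\in[Q,2Q]$ that were not used earlier.

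A slice $\alpha_3=\text{const}$ is contained in a box in $\Z^{2D}$ with $N\asymp(R_1R_2)^D$ elements. The nontrivial characters of $(\cO/\fq)^2$, over all these primes, have $\Omega(Q^{-2})$-separated frequencies. So the large sieve~\cite{Hux} gives $\sum_{\fq}\sum_{\chi\ne1}|\sum_{x\in U}\chi(x)|^2\lesssim N^2$ for every subset $U$ of the slice. A nonzero $\alpha_3$ lies in $O(1)$ of the primes. For the other primes, the slice modulo $\fq$ maps bijectively onto the affine plane over $\F_q$. Parseval's identity and Cauchy--Schwarz therefore give, for every set $T$ of points,
\[\mathbb E_\fq\sum_y\Big||T_y|-\frac{|T|}{q^2}\Big|\lesssim E_1r^2s\sqrt{\frac{\log Q}{Q}},\]
where $T_y$ is the part of $T$ that reduces to $y$. The dual estimate holds for lines, after deleting one pencil. Fix $\fq$ for which these errors, normalized and summed over all test sets, are at most $Q^{-0.4}$.

For a residue point $y$, keep the points that reduce to $y$ and the lines whose reductions contain $y$. They are represented in sublattices of index $q^2$ and $q$, respectively. For all but $O(Q^{-0.2}q^2)$ choices of $y$, no test density increases by more than $O(Q^{-0.2})$. The exceptional classes contain $O(Q^{-0.2}r^2s)$ points, so they meet $O(Q^{-0.1}r^2s^2)$ edges by~\eqref{ST}. The non-exceptional class with the most edges proves the claim.

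\emph{The sample.} Given $r/2\le s\le r$, take one step with $Q=r^{1/(10D)}$. Then take the dual step with $Q$ equal to the new ratio $s/r$, which restores $r/2\le s\le r$. Repeat until $r\le E_1^C$, for a large constant $C$, and let $M$ be the final value of $r$. Then $E_1^{C/2}\le M\le E_1^C$, and the errors add up to $O(M^{-1/(100D)})$. So the final graph is tight of order $M$. Its points are represented in a body $\cB'$ obtained from $\cB$ by passing to a sublattice of index $J\asymp k^3/M^3$. All prime factors of $J$ exceed $E_1^2$.

The final graph has a subgraph $Z$ that becomes standard after some $g\in GL_3(F)$. Its field is all of $F$. Otherwise its representatives $x\in\cB'$ would satisfy $\sigma(gx)\times\tau(gx)=0$ for two distinct embeddings $\sigma,\tau$. This quadratic condition is nontrivial on every slice $\alpha_3=\text{const}$ of the box of $\cB'$. So it holds for a fraction $O(1/R_2)=O(M^{-1/(2D)})$ of the box, whereas $Z$ occupies a fraction $\gtrsim1/E_1$.

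By Lemma~\ref{lem-weak}, a body $\cB''$ in $F^3$ of volume at most $\Lambda M^3$ represents at least $M^3/\Lambda$ points of $Z$, where
\[\log\Lambda\le(\log M)^{o(1)}=(\log E)^{o(1)}.\]

\emph{Returning to $X$.} We claim that $\cB''$ is near $\cB'$ after multiplication by an element of $F$. For each of these points, take nearly primitive representatives $x_p$ and $c_px_p$ in bounded dilates of $\cB'$ and $\cB''$. Scale so that one $c_p$ equals $1$. Ratios of determinants of vectors in either body have height $M^{O(1)}$, and hence so do all $c_p$. Three independent representatives generate a sublattice of index $M^{O(1)}$ in each lattice. So some positive integer $n\le M^{O(1)}$ multiplies each lattice into the other. By near primitivity, after enlarging $n$ by a bounded factor, every $nc_p$ is a divisor of $n^2$ in $\cO$. The divisor bound and the unit theorem leave $M^{o(1)}$ values for $c_p$. Rescale $\cB''$ by the inverse of the most popular one. Then bounded dilates of the two bodies share $M^{3-o(1)}$ vectors, which span $F^3$. As $M^{o(1)}=E_1^{o(1)}$, the claim follows from (B1).

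In particular, the lattices of $\cB'$ and $\cB''$ agree at the primes dividing $J$. At those primes, replace the lattice of $\cB''$ by that of $\cB$. The resulting body contains $\cB''$, is near $\cB$, and has volume $J\vol\cB''\lesssim\Lambda k^3$. So some test set, represented in a body of volume $\lesssim\Lambda k^3$, has final density $\gtrsim1/\Lambda$. The sampling error is $o(1/\Lambda)$, so its initial density is also $\gtrsim1/\Lambda$. By the choice of $E$, we get $E\lesssim\Lambda$, which is the desired contradiction.
\end{proof}

\end{document}
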